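# Kesten's ratio conjecture and a universal local theorem for random walks that avoid a bounded set

Claude

*Autonomous unpublished manuscript*

**Abstract.** We show that every random walk on $\mathbb Z^d$, or on any countable left-orderable group, has exactly the same return probabilities as some skip-free walk on $\mathbb Z$. The same argument gives a sharp universal inequality for the law of the first return time. We deduce Kesten's 1963 ratio conjecture for all recurrent walks. We then prove a local ratio limit theorem for recurrent walks killed on a bounded set. It covers lattice and spread-out walks, with no assumption of moments, regular variation or symmetry.

## 1. Introduction and results

Let $S_n$ be a random walk with step law $p$, and let $T$ be its first return time to its starting point. Put $u_n=\mathbf P(S_n=S_0)$ and $f_n=\mathbf P(T=n)$. Let $f_n^{(r)}$ be the probability that the $r$-th return occurs at time $n$. For a set $B$, put
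$$\tau_B=\min\{n\ge1:S_n\in B\},\qquad \sigma_B=\min\{n\ge0:S_n\in B\}.$$

### Previous results

Kesten and Spitzer [8] proved that $\mathbf P_x(\tau_B>n)/\mathbf P(T>n)$ converges for every irreducible walk on $\mathbb Z^d$ and every finite nonempty $B$. Ornstein [11] and Port and Stone [12] developed the non-lattice theory. Vysotsky [16] found explicit asymptotics of $\mathbf P_x(\tau_B>n)$ for centred walks on the line with finite variance. He pointed out that his method lacks the universality of [8].

The individual probabilities $\mathbf P_x(\tau_B=n)$ are harder than these tails, since they are not monotone in $n$. Kesten studied them in [6], and left the conjecture that for recurrent walks
$$f_n^{(r)}/f_n\longrightarrow r,\qquad r=2,3,\dots \tag{K}$$
He proved (K) for symmetric walks in [7]; see [5, §3.3] for this history. For non-symmetric walks, the proofs known to me go through explicit asymptotics of $f_n$ and require attraction to a stable law [6, 14, 15].

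### New results

A group is *left-orderable* if it has a total order invariant under left multiplication. Examples are $\mathbb Z^d$, all other torsion-free abelian groups, and free groups.

**Theorem 1.** *Let $p\neq\delta_e$ be a probability measure on a countable left-orderable group with identity $e$.*

*(a) There is a random walk on $\mathbb Z$ with steps in $\{-1,0,1,2,\dots\}$ that has the same return probabilities $u_n$ for all $n$.*

*(b) $f_n^{(2)}\le 2f_n$ for every $n\ge3$.*

*(c) If $p(e)=0$, then $T$ stochastically dominates the first return time of simple random walk on $\mathbb Z$.*

Simple random walk gives equality in (b) for every $n\ge 3$. Some hypothesis on the group is needed: uniform steps on $\mathbb Z/2\mathbb Z$ give $f_n^{(2)}/f_n=n-1$.

**Theorem 2 (Kesten's conjecture).** *For every recurrent walk as in Theorem 1, and in particular every nonconstant recurrent walk on $\mathbb Z^d$, (K) holds as $n\to\infty$ through multiples of the period.*

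For the third theorem, let $G=\mathbb Z^a\times\mathbb R^b$ with $d=a+b\in\{1,2\}$. Let $Q=G\cap[0,1)^d$, and let $m$ be Haar measure with $m(Q)=1$. We assume:

**(A)** The walk is recurrent, $p$ is not concentrated on a coset of a proper closed subgroup of $G$, and some convolution power of $p$ is not singular with respect to $m$.

The last condition ("spread out") is automatic on $\mathbb Z^d$. Non-lattice walks that violate it are not treated here.

The walk is of *type II* if $d=1$ and its variance is finite, and of *type I* otherwise. A set is *admissible* if it is bounded, Borel and of positive measure. A *test function* is a bounded Borel function with bounded support. Hats refer to the dual walk $-S$.

For an admissible $B$ and a test function $\psi$, put
$$h_\psi(x)=\mathbf E_x\sum_{l=0}^{\sigma_B}\psi(S_l).$$
By a classical theorem recalled in Section 5, $h_\psi$ has limits $\ell^\pm(\psi)$ at $\pm\infty$ in type II. In type I it has a single limit at infinity, which we denote by both $\ell^+(\psi)$ and $\ell^-(\psi)$. Finally, put
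$$\beta_n=\int_Q\mathbf P_x(\tau_Q=n)\,m(dx).$$
On $\mathbb Z^d$ this is $f_n$.

**Theorem 3.** *Assume (A), and let $B$ be admissible. Then $\beta_{n+1}/\beta_n\to1$, and for every $x\in G$ and every test function $\psi$ the finite limit*
$$\Lambda_B\psi(x)=\lim_{n\to\infty}\beta_n^{-1}\,\mathbf E_x[\psi(S_n);\ \tau_B\ge n]$$
*exists. For all test functions $\varphi$,*
$$\int\varphi\,\Lambda_B\psi\,dm=\tfrac12\big(\hat\ell^+(\varphi)\ell^+(\psi)+\hat\ell^-(\varphi)\ell^-(\psi)\big). \tag{1.1}$$
*In particular, $\mathbf P_x(\tau_B=n)/\beta_n$ converges for every $x$. The limit is a density of $\frac12(\hat\ell^++\hat\ell^-)$, and its integral over $B$ is $1$.*

For example, take $G=\mathbb Z^d$ and $B=\{0\}$. Let $a(x)=\sum_n[u_n-\mathbf P_x(S_n=0)]$ be the potential kernel. By the formula for the Green function in [13], the theorem says that for $x,y\ne0$,
$$\frac{\mathbf P_x(\tau_{\{0\}}=n)}{f_n}\to a(x),\qquad \frac{\mathbf P_x(S_n=y,\ \tau_{\{0\}}>n)}{f_n}\to a(x)a(-y)+\frac{xy}{\sigma^4}.$$
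Here $\sigma^2$ is the variance, and the last term is absent in type I. The form of these lattice limits goes back to Kesten [6]. Summing Theorem 3 over $n$ recovers the Kesten–Spitzer theorem for walks satisfying (A).

### Ideas used from elsewhere

For integer steps, Lemma 4 is Duchon's factorization of generalized Dyck words [4]. Lemma 5 is a version of the classical cycle lemma. The two were combined, for two-letter alphabets, in the enumerative paper [1]. The positivity behind Theorem 1(a) was suggested to me by Kochetkov's count of weighted plane trees [9].

We also use smoothing in the style of Chung and Erdős [3], Nummelin splitting [10], and the subexponential calculus of [2]. Step 4 of Section 5 follows Vysotsky's idea that jumping over the set is costly.

## 2. Proof of Theorem 1

Let $\Gamma$ be a countable group with a left-invariant order. We consider finite words whose letters are elements of $\Gamma$.

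A word $x_1\dots x_n$ has partial products $s_0=e$ and $s_j=x_1\cdots x_j$. It is a *loop* if $s_n=e$. It is an *excursion* if, in addition, $s_j\ge e$ for all $j$. The empty word is an excursion. A *factor* is a subword of consecutive letters. A nonempty excursion is *prime* if no nonempty proper factor of it is an excursion.

Since $h\ge e$ implies $gh\ge g$, we have:

$(*)$ Inserting or deleting a factor that is an excursion does not change whether a word is an excursion.

**Lemma 4.** *Every nonempty excursion can be written uniquely as $y_1w_1y_2w_2\dots y_kw_k$, where the $y_i$ are letters, $y_1\dots y_k$ is prime, and the $w_i$ are excursions. Every word of this form is an excursion.*

*Proof.* The last assertion follows from $(*)$.

For existence, let $y_1$ be the first letter and $w_1$ the longest excursion that starts just after it. Let $y_2$ be the next letter, and continue in the same way. By $(*)$, $y_1\dots y_k$ is an excursion.

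If $y_i\dots y_j$ were an excursion with $2\le i\le j$, then $w_{i-1}y_iw_i\dots y_j$ would be an excursion longer than $w_{i-1}$. If $y_1\dots y_j$ were an excursion with $j<k$, then $y_{j+1}\dots y_k$ would be one, which we have just excluded. So $y_1\dots y_k$ is prime.

For uniqueness, it suffices to show that in any such factorization $w_i$ is the longest excursion starting just after $y_i$. A longer one would have the form $w_iy_{i+1}w_{i+1}\dots y_jw'$, with $j>i$ and $w'$ a prefix of $w_j$. By $(*)$, $y_{i+1}\dots y_jw'$ is then an excursion. Let $g\ge e$ be the product of $y_{i+1}\dots y_j$, and let $h\ge e$ be the product of $w'$. Then $e=gh\ge g\ge e$. Hence $y_{i+1}\dots y_j$ is an excursion, contradicting primality. ∎

Give each letter $x$ the weight $p(x)$, and each word the product of the weights of its letters. Let $t$ mark length, and let $U(t)$ and $E(t)$ be the generating series of loops and of excursions.

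**Lemma 5.** $U=1+tE'/E$.

*Proof.* Call a nonempty excursion of length $n$ *strict* if $s_j>e$ for $0<j<n$. If $V$ is the series of strict excursions, then $E=1/(1-V)$.

Given a loop of length $n\ge1$, let $i$ be the last index in $\{0,\dots,n-1\}$ at which $s_i$ is minimal. Form the word $x_{i+1}\dots x_nx_1\dots x_i$ and distinguish the letter $x_n$. The partial products of this word are the elements $s_i^{-1}s_j$. So it is an excursion, and the distinguished letter lies in its first strict excursion.

Rotating back shows that this is a weight-preserving bijection onto all excursions with such a distinguished letter. Thus $U-1=tV'E=tE'/E$. ∎

Let $\kappa_k$ be the total weight of prime excursions of length $k$, with $\kappa_0=1$. Put
$$\Phi(z)=\sum_{k\ge0}\kappa_kz^k,\qquad z(t)=tE(t),\qquad F(t)=\sum_{n\ge1}f_nt^n=1-1/U(t).$$
The two lemmas say that $z=t\Phi(z)$ and $U=tz'/z$. Differentiating the first identity gives $z'(1-t\Phi'(z))=z/t$. Hence
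$$U=\frac1{1-t\Phi'(z)},\qquad F=t\Phi'(z). \tag{2.1}$$

**Proof of (a).** By (2.1) and Lagrange inversion, $u_n=[z^n]\Phi(z)^n$.

The function $z(t)$ is finite on $[0,1)$ and stays bounded as $t\uparrow1$. Indeed, if $\kappa_k>0$ for some $k\ge2$, this follows from $z\ge t\kappa_kz^k$. Otherwise $z=t/(1-p(e)t)$. So $c=z(1-)$ is finite and positive, and $\Phi(c)=c$.

Therefore $q(k-1)=\kappa_kc^{k-1}$, $k\ge0$, defines a probability law on $\{-1,0,1,\dots\}$ with $q(-1)>0$. Its generating function is $\Phi(cy)/(cy)$. The constant term of the $n$-th power of this function is $[z^n]\Phi^n=u_n$.

**Proof of (b).** Differentiating (2.1) gives $tF'=F+tz\Phi''(z)U$, that is,
$$(1-F)(tF'-F)=tz\Phi''(z).$$
Put $H=2F-F^2=\sum_n(2f_n-f_n^{(2)})t^n$. Then
$$tH'-2H=2(1-F)(tF'-F)-2F=2t\big(z\Phi''(z)-\Phi'(z)\big).$$
In other words,
$$\sum_{n\ge1}(n-2)\big(2f_n-f_n^{(2)}\big)t^n=-2\kappa_1t+2t\sum_{k\ge3}k(k-2)\kappa_k\,z(t)^{k-1}. \tag{2.2}$$
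The series $z(t)$ has nonnegative coefficients, so (b) follows.

**Proof of (c).** Here $f_1=0$ and $H(1)=1-(1-F(1))^2\le1$. By (b), $H$ is the generating function of a law on $\{2,3,\dots,\infty\}$. Since $F=1-\sqrt{1-H}$, the time $T$ is distributed as a sum of $\xi$ independent variables with this law, where $\xi$ is independent of them and $\mathbf Et^\xi=1-\sqrt{1-t}$. So $T$ dominates $2\xi$, which has the law of the return time of simple random walk. ∎

**Steps with durations.** Suppose each step has a positive integer duration, and the pairs (step, duration) are i.i.d. Give the letter $x$ the weight $\mathbf E[s^{\text{duration}};\ \text{step}=x]$. The derivation of (2.2) is unchanged, now over the ring $\mathbb R[[s]]$. Let $F_j(s)$ be the generating function of the elapsed time on the event that the first return takes $j$ steps. We obtain
$$\sum_{0<i<j}F_i(s)F_{j-i}(s)\le 2F_j(s)\quad\text{coefficientwise in }s,\qquad j\ge3. \tag{2.3}$$

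## 3. Smoothing in time, and the proof of Theorem 2

Assume (A). We use the following standard minorization. For every bounded $D\subset G$ and all large $n$, there are $\delta,\rho>0$ such that
$$\mathbf P_0\big(S_n\in dy,\ \max_{i\le n}|S_i|\le\rho\big)\ge\delta\,1_D(y)\,m(dy). \tag{3.1}$$

To see this, let $O_n$ be the open set of points that have a neighbourhood $D$ satisfying (3.1) for some $\delta,\rho$. Some $O_n$ is nonempty, because a convolution of two bounded densities is continuous. Also $O_n+\operatorname{supp}p\subset O_{n+1}$ and $O_n+O_{n'}\subset O_{n+n'}$. By recurrence, the $O_n$ cover $G$.

Let $h$ be the gcd of the semigroup $\{n:0\in O_n\}$. Sending $x\in O_n$ to $n \bmod h$ defines a continuous homomorphism that equals $1$ on $\operatorname{supp}p$. So $h=1$, and (3.1) follows by compactness.

By (3.1) and recurrence, every admissible set is hit almost surely from every point.

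**Marked blocks.** The *cells* are the sets $z+Q$, $z\in\mathbb Z^d$. Fix $k,\delta,\rho$ such that (3.1) holds with $D=Q-Q$ for both $n=k$ and $n=k+1$. Cut time into blocks whose lengths are i.i.d., uniform on $\{k,k+1\}$, and independent of the walk.

Mark the blocks at random as follows. A block is eligible if it stays within distance $\rho$ of its starting point and ends in the cell where it started. An eligible block is marked with probability equal to the Radon–Nikodym derivative of the right side of (3.1) with respect to the left side, evaluated at its total increment.

Given its starting point and its length, a block is then marked with probability $\delta$, and the endpoint of a marked block is uniform in its cell. Consequently, given all endpoints and marks, the contents of the blocks are independent, and *each marked block has length $k$ or $k+1$ with equal probabilities*.

Put $R_n^C(x,dy)=\mathbf P_x(\tau_C=n,\ S_n\in dy)$, and let $\|\cdot\|$ denote total variation.

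**Lemma 6.** *For admissible $C$ and $\varepsilon>0$ there is $c>0$ such that, uniformly in $x\in G$,*
$$\|R^C_{n+1}(x,\cdot)-R^C_n(x,\cdot)\|\le\varepsilon\,\mathbf P_x(\tau_C=n)+O(e^{-cn}).$$

*Proof.* Call a marked block *free* if it starts at distance greater than $\rho$ from $C$. A free block cannot visit $C$. Let $J$ be the number of free blocks before $\tau_C$.

Condition on all endpoints, all marks, and the full contents of the non-free blocks. This determines $J$ and $S_{\tau_C}$, and makes $\tau_C$ a constant plus a binomial $(J,\frac12)$ variable. The weights $b_J(i)=2^{-J}\binom Ji$ satisfy
$$|b_J(i+1)-b_J(i)|\le\varepsilon b_J(i)+2e^{-c'J}\qquad(i\in\mathbb Z)$$
for some $c'=c'(\varepsilon)>0$. This follows from the ratio $(J-i)/(i+1)$ when $i/J$ is near $\frac12$, and from Chernoff's bound otherwise. So for any $\eta>0$, the norm in the lemma is at most
$$\varepsilon\,\mathbf P_x(\tau_C=n)+2e^{-c'\eta n}+\mathbf P_x(\tau_C\ge n,\ J<\eta n).$$

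By (3.1), there is $n_0$ such that a walk within distance $\rho$ of $C$ hits $C$ within $n_0$ steps with probability bounded below. A block starting farther away is free with probability $\delta$. So each group of $n_0$ consecutive blocks contains a free block or a visit to $C$ with conditional probability bounded below. For small $\eta$, Chernoff's bound makes the last term exponentially small. ∎

Say that a probability sequence $g$ belongs to $\mathcal S$ if $g_n>0$ for large $n$, $g_{n+1}/g_n\to1$, and
$$\varepsilon_M:=\limsup_{n\to\infty}\frac1{g_n}\sum_{M<j<n-M}g_jg_{n-j}\longrightarrow0\qquad(M\to\infty).$$
We have the criterion
$$g_{n+1}/g_n\to1\quad\text{and}\quad\limsup_n\,(g*g)_n/g_n\le2\qquad\Longrightarrow\qquad g\in\mathcal S. \tag{3.2}$$
Indeed, removing the terms with $j\le M$ or $j\ge n-M$ from $(g*g)_n$ gives $\varepsilon_M\le2\sum_{j>M}g_j$. Splitting a convolution into the same three ranges shows that, for $g\in\mathcal S$, the convolution of two $O(g_n)$ sequences is $O(g_n)$.

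**Proof of Theorem 2.** Observing the walk at multiples of its period reduces us to period one. By Theorem 1(a), we may then assume that the walk is on $\mathbb Z$ and that $p(-1)>0$. It satisfies (A).

By Theorem 1(b),
$$f_{i+j}/2\ge(f_i/2)(f_j/2)\qquad\text{whenever } i+j\ge3.$$
The support of $f$ has gcd one and is not $\{1\}$, so $f_n>0$ for large $n$. By Fekete's lemma, $f_n^{1/n}$ converges. The limit is $1$, since the walk is null recurrent and so $\sum nf_n=\infty$.

Lemma 6 with $C=\{0\}$ now gives $f_{n+1}/f_n\to1$. By Theorem 1(b) and (3.2), $f\in\mathcal S$.

Suppose that $f_n^{(r)}\sim rf_n$. In the sum $f_n^{(r+1)}/f_n=\sum_jf_jf^{(r)}_{n-j}/f_n$, let $n\to\infty$ and then $M\to\infty$. The ranges $j\le M$, $M<j<n-M$ and $j\ge n-M$ contribute $r$, $0$ and $1$. This proves (K) by induction. ∎

## 4. Avoiding a set requires a single long excursion

Assume (A). A non-lattice walk may never return exactly to its starting point, so we apply (2.3) to a lattice walk embedded in it.

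Let $\mathcal F_n$ be generated by all block lengths, by $S_0,\dots,S_n$, and by the marks of blocks completed by time $n$. The steps after time $n$ are independent of $\mathcal F_n$. For every bounded $D$ there are $n_1$ and $\delta_1>0$ such that, on $\{S_n\in D\}$,
$$\mathbf P\big(\text{a marked block ends in }Q\text{ during }(n,n+n_1]\ \big|\ \mathcal F_n\big)\ge\delta_1. \tag{4.1}$$
Indeed, some block starts during $[n+n_0,n+n_0+k]$. For $n_0$ large, (3.1) shows that it starts in $Q$ with probability bounded below, and it is then marked with probability $\delta$. The same holds for every other cell.

Let $S_0$ be uniform on $Q$. Let $t_0=0$, let $t_1<t_2<\cdots$ be the ends of the marked blocks, and define $Z_i\in\mathbb Z^d$ by $S_{t_i}\in Z_i+Q$. Given $(Z_j,t_j)_{j\le i}$, the point $S_{t_i}$ is uniform in its cell. Hence the pairs $(Z_i-Z_{i-1},t_i-t_{i-1})$ are i.i.d. The time $t_1$ has an exponential tail.

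By (4.1) and recurrence, $Z$ visits every point of $\mathbb Z^d$ infinitely often. Its first return time $\nu$ is therefore finite, with infinite mean. Put
$$T^*=t_\nu,\qquad g_n=\mathbf P(T^*=n).$$

**Lemma 7.** $g\in\mathcal S$.

*Proof.* Put $g_n'=\mathbf P(T^*=n,\ \nu\ge2)$. Summing (2.3) over $j$ gives
$$(g*g)_n\le2g_n+\mathbf P(t_2=n),\qquad (g'*g')_n\le2g'_n. \tag{4.2}$$

Given all endpoints, all marks and the lengths of the unmarked blocks, $T^*$ is a constant plus a binomial $(\nu,\frac12)$ variable. In particular, $g'$ is positive at two consecutive integers. By (4.2), $g'/2$ is supermultiplicative, and hence eventually positive. Since $\sum ng'_n=\infty$, Fekete's lemma gives $(g_n')^{1/n}\to1$. Thus $g_n^{1/n}\to1$.

For small $\eta$, the probability $\mathbf P(T^*\ge n,\ \nu<\eta n)\le\mathbf P(t_{\lceil\eta n\rceil}\ge n)$ is exponentially small. The binomial estimate in Lemma 6 therefore gives
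$$|g_{n+1}-g_n|\le\varepsilon g_n+O(e^{-c(\varepsilon)n}),$$
so $g_{n+1}/g_n\to1$. Finally, $\mathbf P(t_2=n)=o(g_n)$, so (4.2) and (3.2) apply. ∎

Write $P_n^B(x,dy)=\mathbf P_x(\tau_B\ge n,\ S_n\in dy)$.

**Lemma 8.** *For admissible $B$ and $C$, we have $\sup_{x\in C}P_n^B(x,C)=O(g_n)$. Moreover, $\beta_n\asymp g_n$ and $\beta_{n+1}/\beta_n\to1$.*

*Proof.* Enlarge $C$ so that it contains $B$ and $Q-Q$.

*(i) We show that $r_n:=\sup_{x\in C}\mathbf P_x(\tau_C=n)=O(g_n)$.*

Let $S_0$ be uniform on $Q$. The times $t_i$ with $Z_i=0$ form a renewal process with gap law $g$. By (3.1), there are $n_0$ and $\delta_0>0$ such that $\mathbf P(S_{n_0}\in x+Q)\ge\delta_0$ for all $x\in C$. Independently, with probability $\mathbf P_x(\tau_C=n)$, the path $x+S_{n_0+j}-S_{n_0}$, $j\ge1$, first enters $C$ at $j=n$.

Suppose both events occur. Since $C\supset Q-Q$, the walk avoids $Q$ during $(n_0,n_0+n)$. Also $S_{n_0+n}\in C+Q$. By (4.1), a renewal follows within $n_1$ steps with probability at least $\delta_1$. In that case some renewal gap starts by time $n_0$ and has length in $[n,n+n_0+n_1]$. Hence
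$$\delta_0\delta_1r_n\le(n_0+1)\sum_{j=0}^{n_0+n_1}g_{n+j}=O(g_n).$$

*(ii) A general bound.* Let $\zeta$ be a stopping time such that $\mathbf P(\zeta\le i+n_1\mid\mathcal F_i)\ge\delta_1$ on $\{S_i\in C\}$ for all $i$. Both $\tau_B$ and $T^*$ have this property for suitable $n_1,\delta_1$. Let $w_n\le1$ be the least constant such that, for all $i$,
$$\mathbf P(\zeta\ge i+n,\ S_{i+n}\in C\mid\mathcal F_i)\le w_n\quad\text{a.s. on }\{S_i\in C\}.$$
We claim that $w_n=O(g_n)$, uniformly in the starting law.

Let $i+\gamma$ be the time of the $n_1$-th visit to $C$ after time $i$. Conditionally on $\mathcal F_i$, on $\{S_i\in C\}$, we have

- $\mathbf P(\zeta>i+\gamma)\le1-\delta_1$;
- $\mathbf P(\gamma=j)\le r_j^{*n_1}=O(g_j)$;
- $\mathbf P(\gamma\ge n,\ S_{i+n}\in C)\le\sum_{l=1}^{n_1}r_n^{*l}=O(g_n)$.

Decompose according to $\gamma$. For a constant $K$, all large $M$ and all $n>M$, we get
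$$w_n\le Kg_n+(1-\delta_1)\max_{1\le j\le M}w_{n-j}+K\sum_{M<j<n}g_jw_{n-j}.$$
With $W_n=\max_{M<i<n}w_i/g_i$, this gives
$$w_n/g_n\le K_M+\big(1-\delta_1+K\varepsilon_M+o(1)\big)W_n.$$
Choosing $M$ with $K\varepsilon_M<\delta_1$ proves the claim. The case $\zeta=\tau_B$, $i=0$ is the first assertion of the lemma.

*(iii) The sequence $\beta_n$.* The first assertion gives $\beta_n=O(g_n)$. Lemma 6 then gives $\beta_{n+1}-\beta_n=o(g_n)$.

Take $\zeta=T^*$, with $S_0$ uniform on $Q$. On $\{T^*=n\}$, either the walk visits $Q$ during $(M,n-M)$, or it makes consecutive visits to $Q$ at times $i$ and $n-l$ with $0\le i,l\le M$. The law of $S_i$ is at most $m$. Therefore
$$g_n\le\sum_{M<i<n-M}w_iw_{n-i}+\sum_{i,l\le M}\beta_{n-i-l}\le\big(K'\varepsilon_M+o(1)\big)g_n+(M+1)^2\beta_n.$$
Taking $M$ large gives $g_n=O(\beta_n)$, which completes the proof. ∎

Let $N_B(x,dz)=\sum_{i\ge0}\mathbf P_x(\tau_B>i,\ S_i\in dz)$.

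**Lemma 9.** *Let $B\subset C$ be admissible, and let $\psi$ be a test function vanishing off $C$. Uniformly in $x\in C$,*
$$P_n^B\psi(x)=\int_CN_B(x,dz)\,R_n^Ch_\psi(z)+o(\beta_n). \tag{4.3}$$

*Proof.* By Lemma 8 and the Markov property, paths that visit $C$ during $(M,n-M)$ contribute at most $(K\varepsilon_M+o(1))g_n$ in absolute value. The other paths contribute exactly
$$\sum_{i,l\le M}\int_C\mathbf P_x(\tau_B>i,\ S_i\in dz)\int_CR^C_{n-i-l}(z,dw)\,\mathbf E_w[\psi(S_l);\ \sigma_B\ge l].$$
By Lemmas 6 and 8, replacing $R^C_{n-i-l}$ by $R_n^C$ costs $o(g_n)$ for fixed $M$. By Lemma 8, the first and last factors are $O(g_i)$ and $O(g_l)$, uniformly on $C$. These bounds are summable, so we may let $M\to\infty$. ∎

## 5. Proof of Theorem 3

We use the classical existence of the hitting distribution from infinity. It is due to Spitzer [13, §§14, 30] for lattice walks, and to Ornstein [11] and Port and Stone [12] beyond the lattice case.

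> Under (A), let $D$ be a box in $G$ with $m(D)>0$, and let $\chi$ be bounded and Borel. Then $\mathbf E_x\chi(S_{\sigma_D})$ converges as $|x|\to\infty$ in type I, and as $x\to+\infty$ and $x\to-\infty$ in type II.

By (3.1), $h_\psi$ is bounded. If the box $D$ contains $B$ and the support of $\psi$, then $h_\psi(x)=\mathbf E_xh_\psi(S_{\sigma_D})$. So the limits $\ell^\pm$ exist, and so do $\hat\ell^\pm$.

For admissible $C$, define a measure on $C\times C$, and the density of its first marginal, by
$$\mu_n^C(dz,dw)=\beta_n^{-1}m(dz)R_n^C(z,dw),\qquad e_n^C(z)=\beta_n^{-1}\mathbf P_z(\tau_C=n).$$
Reversing the order of the steps shows that
$$\mu_n^{-C}\text{ is the image of }\mu_n^C\text{ under }(z,w)\mapsto(-w,-z). \tag{5.1}$$

By duality, $\int\varphi(x)N_B(x,dz)\,m(dx)=\hat h_\varphi(z)\,m(dz)$. If $C\supset B$ and $\varphi,\psi$ vanish off $C$, then (4.3) gives
$$I_n:=\beta_n^{-1}\int\varphi\,P_n^B\psi\,dm=\iint\hat h_\varphi(z)\,h_\psi(w)\,\mu_n^C(dz,dw)+o(1). \tag{5.2}$$
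Neither $I_n$ nor the integrand depends on $C$. We will let $n\to\infty$ and then $C\uparrow G$.

**Step 1: the total mass $|\mu_n^C|$ tends to one.** Take $\varphi=\psi=1_B$, so that $\hat h_\varphi=h_\psi=1$. Then (5.2) reads $|\mu_n^B|=|\mu_n^C|+o(1)$. Since $|\mu_n^Q|=1$, comparison through $C\cup Q$ gives $|\mu_n^C|\to1$ for every admissible $C$.

**Step 2: the mass leaves bounded sets.** Take $\psi=1_B$ in (4.3) and use $N_B(x,\cdot)\ge\delta_x$. This gives
$$e_n^C(x)\le e_n^B(x)+o(1)\qquad(B\subset C,\ x\in C). \tag{5.3}$$
Put $\bar e^C(z)=\limsup_ne_n^C(z)$. Suppose $D$ is admissible and $C\supset z+D-D$. For each $y\in D$, (5.3) and translation invariance give
$$e_n^C(z)\le e_n^{z-y+D}(z)+o(1)=e_n^D(y)+o(1).$$
Pass to a subsequence realizing $\bar e^C(z)$, and integrate over $y\in D$. By Fatou's lemma and Step 1, $\bar e^C(z)\le1/m(D)$.

Thus $\bar e^C\to0$ locally uniformly as the box $C$ increases to $G$. For fixed $C$, the functions $e_n^C$ are eventually uniformly bounded on $C$. The reverse Fatou lemma and (5.1) now show that, for every bounded Borel $D$,
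$$\lim_{C\uparrow G}\limsup_{n\to\infty}\mu_n^C(z\in D\text{ or }w\in D)=0. \tag{5.4}$$

**Step 3: type I.** The bounded functions $\hat h_\varphi$ and $h_\psi$ converge at infinity. By (5.2), Step 1 and (5.4), $I_n$ converges to the right side of (1.1).

**Step 4: type II.** The walk is now centred, with finite variance. Take $C=G\cap[-L,L]$ with $L\ge1$. In this step, the constants $K,c>0$ do not depend on $L$. We need three estimates.

(i) With $C_0=G\cap(-1,1)$, we have $\mathbf P_y(\tau_{C_0}>n)\le K(1+|y|)n^{-1/2}$. For $|y|\ge1$ this is [16, Lemma 1]. For $|y|<1$, condition on the first step.

(ii) The law of $S_n-S_0$ is at most $Kn^{-1/2}m$ plus a measure of mass $O(e^{-cn})$. Indeed, $p^{*k}\ge\delta m|_Q$. So, apart from an exponentially small mass, the law of the sum of the first $\lfloor n/2\rfloor$ steps has $m|_Q$ as a convolution factor. The concentration function of the sum of the remaining steps is $O(n^{-1/2})$, by the Kolmogorov–Rogozin inequality.

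(iii) We have $\beta_n\ge cn^{-3/2}$ for large $n$. Indeed, a sequence with positive sum has a cyclic shift whose partial sums are all positive. With the local central limit theorem, this gives
$$\mathbf P_0(S_1,\dots,S_n>0,\ S_n\le1)\ge n^{-1}\mathbf P_0(0<S_n\le1)\ge cn^{-3/2}.$$
The left side is $O(\beta_n)$, by Lemma 8 applied to the set $G\cap[-1,0]$.

By duality,
$$\int_G\mathbf P_v(\tau_C=j)\,m(dv)=\int_C\hat{\mathbf P}_w(\tau_C\ge j)\,m(dw)=\sum_{i\ge j}\beta_i|\mu_i^C|.$$
By Step 1, this is asymptotic to the same quantity for $C_0$. By (i), it is therefore at most $Kj^{-1/2}$ for $j\ge j_0(L)$.

Split $n$ steps into three nearly equal parts. Use (i) on the first, (ii) on the second, and the last bound on the third. For all $y$ and all $n\ge n_0(L)$, we get
$$\mathbf P_y(\sigma_C=n)\le K(1+|y|)n^{-3/2}. \tag{5.5}$$
The same bound holds for the dual walk.

For $n\ge2$, a path counted by $\mu_n^C(z>0>w)$ contains a step $v<-L$ from a point $y>0$ to a point $y+v<0$. Reversing the part before this step gives
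$$\beta_n\,\mu_n^C(z>0>w)\le\int_{v<-L}p(dv)\int_{0<y<|v|}m(dy)\sum_{i+j=n-1}\hat{\mathbf P}_y(\sigma_C=i)\,\mathbf P_{y+v}(\sigma_C=j).$$
Apply (5.5) to the larger of $i$ and $j$, and sum over the other. The inner sum is at most $K|v|n^{-3/2}$. By (iii),
$$\limsup_{n\to\infty}\mu_n^C(z>0>w)\le K\int_{|v|>L}v^2\,p(dv),$$
which tends to zero as $L\to\infty$. The quadrant $\{z<0<w\}$ is treated in the same way.

By (5.1), the quadrants $\{z,w>0\}$ and $\{z,w<0\}$ have equal mass. By Step 1 and (5.4), each of these masses tends to $\frac12$ as $n\to\infty$ and then $L\to\infty$. Now (5.2) and (5.4) show that $I_n$ converges to the right side of (1.1).

**Step 5: convergence at every point.** Fix $x$ and $\psi$. Write $N_B(x,\cdot)=N^{\rm a}+N^{\rm s}$ for the Lebesgue decomposition with respect to $m$. The measure $N^{\rm s}$ is finite, because the singular part of $p^{*i}$ has exponentially small mass.

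Let $C$ be a box that is a union of cells and contains $x$, $B$ and the support of $\psi$. By (4.3),
$$\beta_n^{-1}P_n^B\psi(x)=\int_C\beta_n^{-1}R_n^Ch_\psi\,dN^{\rm a}+\int_C\beta_n^{-1}R_n^Ch_\psi\,dN^{\rm s}+o(1).$$

The functions $\beta_n^{-1}R_n^Ch_\psi=\beta_n^{-1}P_n^C(1_Ch_\psi)$ are eventually uniformly bounded on $C$. By Steps 3 and 4, applied with $C$ in place of $B$, their integrals against test functions converge. So their integrals against any function in $L^1(C)$ converge. Hence the first term converges as $n\to\infty$.

The absolute value of the second term has upper limit at most $\|h_\psi\|_\infty\int_C\bar e^C\,dN^{\rm s}$. Applying (5.3) to the cell containing $z$ shows that $\bar e^C(z)$ is bounded uniformly in $C$ and $z\in C$. By Step 2 and dominated convergence, this upper limit tends to zero as $C\uparrow G$.

Thus $\beta_n^{-1}P_n^B\psi(x)$ is a Cauchy sequence, and $\Lambda_B\psi(x)$ exists. By Lemma 8 and dominated convergence, $\int\varphi\,\Lambda_B\psi\,dm=\lim I_n$, which is (1.1). The final assertions of the theorem follow by taking $\psi=1_B$, since $\ell^\pm(1_B)=\hat\ell^\pm(1_B)=1$. ∎
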